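# Multiply transitive groups of finite Morley rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group of finite Morley rank acting definably on an infinite set has infinitely many orbits on quadruples. In particular, there is no infinite 4-transitive group of finite Morley rank. We also classify the Moufang sets of finite Morley rank with nilpotent root groups, and the Zassenhaus groups of finite Morley rank. No hypothesis is made on simple sections.

## 1. Introduction

Knop [Kn] classified the multiply transitive actions of algebraic groups. None is 4-transitive. Borovik and Deloro [BD, §3] point out that nothing similar is known in finite Morley rank. They add that it is unclear whether such a classification would be substantially easier than a large part of the Cherlin–Zilber conjecture. We settle the 4-transitive case, in a stronger form.

**Theorem A.** *A group of finite Morley rank acting definably on an infinite set $X$ has infinitely many orbits on $X^4$. In particular, it is not 4-transitive.*

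This is sharp, since $\mathrm{PGL}_2(K)$ is 3-transitive on $\mathbb P^1(K)$.

Previously, 4-transitivity had been excluded for sharply 4-transitive actions (Tits, Hall), for $\operatorname{rk}X=1$ (Hrushovski), and for $\operatorname{rk}X=2$ (Altınel–Wiscons); see [BD, §3]. In general, Borovik and Cherlin [BoC] bounded the degree of transitivity by a function of $\operatorname{rk}X$, through generic transitivity. Their conjectured bound $\operatorname{rk}X+2$ on generic transitivity, recently proved in algebraically closed fields [ACF], also grows with $\operatorname{rk}X$.

A *Moufang set* is a set $X$ with permutation groups $U_x$ ($x\in X$), the *root groups*. Each $U_x$ fixes $x$ and is regular on $X\setminus\{x\}$, and the $U_x$ form a conjugacy class in the *little projective group* $G=\langle U_x:x\in X\rangle$. The Moufang set is *proper* if $G$ is not sharply 2-transitive. It has finite Morley rank if all these data are definable in a structure of finite Morley rank. It is conjectured that every infinite proper Moufang set of finite Morley rank is a projective line ([BN, Question B.17], [Wi14]).

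**Theorem B.** *Consider an infinite proper Moufang set of finite Morley rank. If its root groups are nilpotent, or contain no copy of $\mathbb Z(2^\infty)$, then $(G,X)\cong(\mathrm{PSL}_2(K),\mathbb P^1(K))$ for an algebraically closed field $K$.*

Abelian root groups were treated in [DT, Wi10, Wi11], under additional hypotheses in odd characteristic. The most general results are those of Wiscons [Wi14], for hereditarily proper Moufang sets of odd type. He requires the two-point stabiliser to be nilpotent, or to have only algebraic simple sections of odd type. In the second case he leaves open a configuration with simple root groups. Grüninger [Gr] handles abelian root groups of finite dimension over a suitable infinite field.

Theorem B covers all hereditarily proper Moufang sets of finite Morley rank, hence all special ones. Indeed, in odd type their root groups have no involutions [Wi14, §4], and in even type there is no $\mathbb Z(2^\infty)$. It also gives an analogue of the Hering–Kantor–Seitz theorem.

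**Corollary.** *Let an infinite 2-transitive group of finite Morley rank have a point stabiliser with a definable nilpotent normal subgroup that is regular on the remaining points. Then the group is $\mathrm{AGL}_1(K)$ or $\mathrm{PGL}_2(K)$ in its natural action.*

A *Zassenhaus group* is a 2-transitive group with nontrivial two-point stabilisers and trivial three-point stabilisers.

**Theorem C.** *Every infinite Zassenhaus group of finite Morley rank is $\mathrm{PGL}_2(K)$ acting on $\mathbb P^1(K)$, with $K$ algebraically closed.*

Earlier results include the sharply 3-transitive case [Ne], the split case with an involution fixing two points [DN], and the case of Moufang sets of odd type [Wi14].

**Method.** One step in our proof of Theorem A resembles the Key Lemma of Altınel, Corredor and Deloro [ACD] on quasi-Frobenius pairs $(C<G)$. There, trivial intersections attach each involution to a unique conjugate of $C$. This forces involutions to invert certain subgroups, and the product of two such involutions then centralises them.

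We attach to an involution its set of fixed points instead. In a minimal counterexample to Theorem A these sets are finite, and the same mechanism gives a contradiction (Lemma 3 and §4). The Key Lemma's conclusion about centralisers is used directly in §5.2.

We do not classify arbitrary 3-transitive groups. The Moufang conjecture remains open for non-nilpotent root groups containing $\mathbb Z(2^\infty)$.

## 2. Background

Groups act on the right. We write $F(S)$ for the fixed set of $S$, $d(S)$ for its definable hull, and $S^\#=S\setminus\{1\}$.

A *$p$-torus* is a divisible abelian $p$-group. A *decent torus* is the definable hull of a divisible abelian torsion group. A *$p$-unipotent* group is a definable connected nilpotent $p$-group of bounded exponent.

A group is $U_2^\perp$ if it has no infinite elementary abelian 2-subgroup. A connected group with involutions has *odd type* if it is $U_2^\perp$, and *even type* if it has no nontrivial 2-torus.

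We use basic rank theory [BN] and the following facts about groups of finite Morley rank.

**F1** [BN, ABC]. In a definable quotient, $p$-elements lift to $p$-elements. A group without involutions is 2-divisible. Sylow 2-subgroups are conjugate. In a $U_2^\perp$ group they are finite extensions of 2-tori of finite Prüfer rank, so there are finitely many classes of involutions. Being $U_2^\perp$ passes to definable sections.

**F2** [Ch, AB]. Maximal decent tori are conjugate, and so are maximal $p$-tori. If $T$ is a decent torus or a $p$-torus, then $N_G(T)/C_G(T)$ is finite. If $G$ is connected, then $C_G(T)$ is connected and its conjugates cover a generic subset of $G$.

**F3** [BuC]. In a connected group without nontrivial $p$-unipotent subgroups, every $p$-element lies in a $p$-torus. A $p$-element centralising a maximal $p$-torus belongs to it.

**F4** [BBC, BN]. If a four-group $V$ acts definably on a group $N$ without involutions, then $N=\langle C_N(v):v\in V^\#\rangle$. In a connected group without involutions, the centraliser of a definable involutory automorphism is connected. In any group, a definable involutory automorphism without nontrivial fixed points is inversion. In an infinite connected group, every element has infinite centraliser.

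**F5.** A connected, definably primitive, generically 2-transitive group has odd or even type [BoC, Lemma 5.8]. A simple group of even type is algebraic over an algebraically closed field of characteristic 2 [ABC]. Its algebraic tori are decent tori ([Wa], [ABC, §I.4]). A connected group normalising it induces inner automorphisms on it [BN, Theorem 8.4].

**F6** [BN, ABC, MP]. An infinite field is algebraically closed. It has no proper infinite definable subring and no nontrivial definable group of automorphisms. Any infinite definable multiplicative subgroup generates it additively. We use two forms of Zilber's field theorem, for a group $M$ acting definably and faithfully on an infinite abelian group $A$, transitively on $A^\#$.

- If $M$ is nilpotent, then $A\rtimes M\cong K_+\rtimes K^\times$ for a definable field $K$.
- If $M$ is connected with infinite centre, then $A$ is a finite-dimensional vector space over a definable field, $M$ acts linearly, and $Z(M)$ acts by scalars.

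**F7.** An infinite sharply 3-transitive group of finite Morley rank is $\mathrm{PGL}_2(K)$ on $\mathbb P^1(K)$ [Ne]. A 2-transitive algebraic action of a simple algebraic group is that of $\mathrm{PGL}_{m+1}(K)$ on $\mathbb P^m(K)$ [Kn].

## 3. Three lemmas

The first lemma extends a genericity argument from [Wi14, §4].

**Lemma 1.** *Let a connected group $G$ act definably on $X$, and let $\bar x\in X^k$. Then $G_{\bar x}$ contains a maximal decent torus of $G$ in each of the following cases:*

1. *the elements of $G_{\bar x}$ with finitely many fixed points form a subset of full rank in $G_{\bar x}$;*
2. *$G$ has finitely many orbits on $X^{k+1}$.*

*Proof.* Let $O$ be the orbit of $\bar x$ and put
$$\Omega=\{(g,\bar y)\in G\times O:\bar yg=\bar y\}.$$
Then $\operatorname{rk}\Omega=\operatorname{rk}O+\operatorname{rk}G_{\bar x}=\operatorname{rk}G$. Let $\Omega'\subseteq\Omega$ consist of the pairs with $F(g)$ finite.

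We claim that $\operatorname{rk}\Omega'=\operatorname{rk}G$. This is clear in case 1. In case 2, the same computation, orbit by orbit, shows that $\{(g,\bar z):\bar z\in F(g)^{k+1}\}$ has rank $\operatorname{rk}G$. Each pair in $\Omega\setminus\Omega'$ has infinitely many extensions in this set. So $\operatorname{rk}(\Omega\setminus\Omega')<\operatorname{rk}G$, proving the claim.

The projection $\Omega'\to G$ has finite fibres, so its image is generic. By F2, there is $(g,\bar y)\in\Omega'$ such that $g$ centralises a maximal decent torus $\Theta$. The connected group $\Theta$ stabilises the finite set $F(g)$, so it fixes $\bar y$. Now conjugate $\bar y$ to $\bar x$. ∎

**Lemma 2.** *Let a connected group $G$ act faithfully and definably primitively on an infinite set $X$, with finitely many orbits on $X^2$. Then one of the following holds.*

- **(a)** *$G$ has a definable regular abelian normal subgroup.*
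- **(b)** *$G$ is a simple algebraic group in characteristic 2, and each point stabiliser is Zariski closed and contains a maximal torus.*
- **(c)** *$G$ has odd type.*

*Proof.* The set $X$ has degree 1, so the action is generically 2-transitive. By F5 we may assume that $G$ has even type and that (a) fails. Nontrivial definable normal subgroups are transitive. The minimal ones are therefore infinite, connected and nonabelian, hence simple.

Let $E\le G$ be an infinite definable connected elementary abelian 2-group. It centralises every definable connected subgroup $N$ without involutions that it normalises. Otherwise, take a counterexample $N$ of least rank and a four-group $V\le E/C_E(N)$. By F4, the groups $C_N(v)$ for $v\in V^\#$ are connected and generate $N$. They are proper and $E$-invariant, so $E$ centralises them, a contradiction.

Take a minimal definable normal subgroup $N$. If it has no involutions, then $C_G(N)\ge E$. In that case $C_G(N)$ is regular, hence also minimal normal, and we replace $N$ by it. So we may assume that $N$ has even type. By F5, $N$ is algebraic and $G=N\times C_G(N)$.

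A maximal algebraic torus $\Theta$ of $N$ fixes a point $x$, by Lemma 1. Thus $N$ is not regular, so $C_G(N)=1$. The $G_x$-conjugates of $\Theta$ generate a closed connected subgroup $B_0\trianglelefteq G_x$. By the Frattini argument, $G_x=B_0N_{G_x}(\Theta)$. So $B_0$ has finite index in $G_x$, and $G_x$ is closed. ∎

The next lemma resembles the inversion argument of [ACD]; compare also [DW, Proposition 1].

**Lemma 3.** *Let a connected group $G$ of odd type act definably on $X$, with $F(i)$ finite for every involution $i$. Let $T$ be a maximal 2-torus.*

1. *$C_G(T)$ fixes $F(T)$ pointwise.*
2. *A 2-element interchanging two points is an involution.*
3. *An involution that normalises $T$ and moves a point of $F(T)$ inverts $T$.*

*Proof.* The set $F(T)$ is finite and $C_G(T)$ is connected, which gives 1.

For $t\in T^\#$, the divisible group $T$ stabilises the finite set $F(t)$, so $F(t)=F(T)$. By F2 and F3, every nontrivial 2-element of $G$ therefore has exactly $|F(T)|$ fixed points. If a 2-element $w$ interchanges two points, then $F(w^2)\supsetneq F(w)$, so $w^2=1$. This gives 2.

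Let $w$ be as in 3. The group $R=\{tt^w:t\in T\}$ is divisible and commutes with $w$, so it fixes $F(w)$ pointwise. If $R\ne1$, then $F(w)\subseteq F(R)=F(T)$. These sets have the same size, so they are equal, contrary to hypothesis. Hence $R=1$. ∎

## 4. Proof of Theorem A

Suppose that $G$ has finitely many orbits on $X^4$, with $X$ infinite and $\operatorname{rk}G$ minimal. Passing to $G^\circ$ and an infinite orbit, we may assume that $G$ is connected and transitive.

Choose a proper definable subgroup $M$ of maximal rank containing a point stabiliser. The action on the infinite set $G/M$ still has finitely many orbits on quadruples. The group $M^\circ$ is not normal, since otherwise every orbit on $(G/M)^2$ would have rank at most $\operatorname{rk}(G/M)$. Hence $N_G(M^\circ)$ is a maximal proper definable subgroup containing $M$. Passing to its cosets and factoring out the kernel, we may assume that the action is faithful and definably primitive. So Lemma 2 applies.

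The following descent is a variant of Witt's lemma on fixed sets.

**Claim.** *Let $Q\le G$ be a nontrivial $p$-torus or, in case (c), a subgroup of order 2. Then $F(Q)$ is finite.*

*Proof.* Let $L\le G$ be definable. We first show that the $G$-conjugates of $Q$ contained in $L$ fall into finitely many $L$-classes. For subgroups of order 2 this is F1.

If $Q$ is a $p$-torus, each such conjugate is $L$-conjugate into a fixed maximal $p$-torus of $L$, hence into a fixed maximal $p$-torus $T$ of $G$. Two $G$-conjugate subgroups of $T$ are $N_G(T)$-conjugate, by conjugacy of maximal $p$-tori in the centraliser of one of them. As $N_G(T)/C_G(T)$ is finite, $T$ contains only finitely many conjugates of $Q$.

These $L$-classes correspond to the orbits of $N_G(Q)$ on the $Q$-fixed points of $G/L$. Apply this to each of the finitely many $G$-orbits on $X^4$. We find that $N_G(Q)$ has finitely many orbits on $F(Q)^4$. So does its finite-index subgroup $C_G(Q)$.

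If $F(Q)$ were infinite, minimality would give $C_G(Q)=G$. Then $F(Q)=X$, contradicting faithfulness. ∎

**Case (a).** Identify $X$ with the regular abelian normal subgroup $A$, which is connected. The stabiliser $B=G_0\cong G/A$ is connected and has finitely many orbits on $A^2$. For fixed $a$, distinct pairs $(a,ma)$ with $m\in\mathbb Z$ lie in distinct orbits. So $A$ is a torsion group, and by primitivity it has prime exponent $p$.

The unique generic $B$-orbit on $A^2$ is invariant under the commuting action of $\mathrm{GL}_2(\mathbb F_p)$. For $(a,b)$ in this orbit, the stabiliser of $\langle a,b\rangle$ in $B$ therefore induces $\mathrm{GL}_2(\mathbb F_p)$ on it. By F1, $B$ has a nontrivial $q$-element for some prime $q\ne p$.

A $q$-unipotent subgroup of $B$ centralises $A$, since connected soluble groups of bounded exponent are nilpotent. It is therefore trivial. By F3, $B$ has a nontrivial $q$-torus. By Lemma 1, some nontrivial $q$-torus $Q$ fixes both $0$ and a nonzero element of $A$.

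Now $C_A(Q)=C_A(Q_0)$ for some finite $Q_0\le Q$. This group is the image of $A$ under averaging over $Q_0$, so it is connected. Being nontrivial, it is infinite, contradicting the Claim.

**Case (b).** Let $\Theta\le G_x$ be a maximal torus. Some root subgroup $V$ relative to $\Theta$ is not contained in $G_x$. If $\dim\Theta\ge2$, a nontrivial 3-torus of $\Theta$ centralises $V$. It fixes the infinite set $xV$ pointwise, contradicting the Claim. So $\dim\Theta=1$. Then $\dim G=3<\dim X^4$, which is also a contradiction.

**Case (c).** By the Claim, Lemma 3 applies. Since $X^3$ has degree 1, it has a unique generic orbit. This orbit is invariant under permutations of the coordinates. Choose $(x_1,x_2,x_3)$ in it. The $x_k$ are distinct, and the stabiliser of $\{x_1,x_2,x_3\}$ induces $\mathrm{Sym}(3)$ on this set.

By Lemma 1, a maximal 2-torus $T$ of $G$ fixes all three points. By the Frattini argument and F1, there are 2-elements $w,w'\in N_G(T)$ inducing $(x_1\,x_2)$ and $(x_2\,x_3)$. By Lemma 3 they are involutions inverting $T$. So $ww'$ centralises $T$, and hence fixes $F(T)$ pointwise. But $ww'$ induces a 3-cycle on $\{x_1,x_2,x_3\}$. This contradiction proves Theorem A. ∎

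## 5. Moufang sets

Consider an infinite Moufang set of finite Morley rank with little projective group $G$. Fix two points $0,\infty$ and put $U=U_\infty$ and $H=G_{0,\infty}$. Then $G=\langle U_0,U_\infty\rangle$ and $G_\infty=U\rtimes H$. We identify $X\setminus\{\infty\}$ with $U$, on which $H$ acts faithfully by conjugation. We need four known facts.

**M1** [Wi11, Proposition 2.3]. The groups $G$, $U$ and $H$ are connected.

**M2** [DS]. For $a\in U^\#$, a unique element $\mu_a\in U_0aU_0$ interchanges $0$ and $\infty$. Thus $\mu_{a^{-1}}=\mu_a^{-1}$, and $\mu_a^h=\mu_{a^h}$ for $h\in H$. If the Moufang set is proper and $U$ is abelian, then it is special [Se], and consequently $\mu_a^2=1$ [DS, §5].

**M3** [Wi14, §2]. Let $S\subseteq H$ be such that $Y=F(S)$ is infinite. The groups $C_{U_y}(S)$, for $y\in Y$, induce a Moufang set on $Y$. They generate a definable connected group $G_Y$, which commutes with the pointwise stabiliser $G_{(Y)}$. We put $U_Y=C_U(S)$. If $a\in U_Y^\#$, then $\mu_a\in G_Y$.

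Call such a set $Y$ a *line* if the induced Moufang set is the projective line over an algebraically closed field $K_Y$.

**M4** [Wi14, §3]. If $Y$ is a line, then $G_Y$ is $\mathrm{SL}_2(K_Y)$ or $\mathrm{PSL}_2(K_Y)$. The setwise stabiliser of $Y$ is the central product $G_YG_{(Y)}$. In particular, it acts on $Y$ as $\mathrm{PGL}_2(K_Y)$.

### 5.1. Root groups without involutions

**Proposition 4.** *If $G$ has odd type and $U$ has no involutions, then $(G,X)\cong(\mathrm{PSL}_2(K),\mathbb P^1(K))$.*

*Proof.* We use induction on $\operatorname{rk}U$. By Lemma 1, $G_\infty$ contains a maximal 2-torus of $G$. This torus embeds in $G_\infty/U\cong H$. So $H$ contains a maximal 2-torus $T$ of $G$, and the Moufang set is proper.

The little projective group of an infinite induced Moufang set has odd type, by F1 and 2-transitivity. By induction, the fixed set of a nontrivial subgroup of $H$ is therefore finite or a line. The field of any line has characteristic different from 2.

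For $1\ne Q\le T$, the group $C_U(Q)$ is connected, by repeated use of F4 and the descending chain condition. So $F(Q)$ is $\{0,\infty\}$ or a line.

**Step 1. Every involution fixes exactly two points.**

Suppose not. By F3, the set $\mathcal L$ of lines $F(v)$, with $v$ an involution of $T$, is nonempty. Let $r$ be the Prüfer rank of $T$. (The reduction to $r=2$ below parallels [Wi14, §5].)

*Suppose that $r=1$.* Let $i$ be the involution of $T$ and put $Y=F(i)$. Every maximal 2-torus of $G_Y$ is maximal in $G$ and commutes with $i$. So it contains $i$, by F3.

Choose $a\in U^\#$ inverted by $i$, for example a nontrivial commutator $[u,i]$. By M2, $i\mu_a$ is an involution interchanging $0$ and $\infty$. By Sylow conjugacy in the stabiliser of $\{0,\infty\}$, some involution $j$ interchanging these points normalises $T$. It commutes with $i$, so it stabilises $Y$.

By M4, $j$ acts on $G_Y$ as conjugation by a semisimple element. So it centralises a maximal 2-torus of $G_Y$. By F3 it lies in that torus, whence $j=i$. This is absurd.

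*So $r\ge2$.* Let $Y=F(v)\in\mathcal L$. The group $T$ stabilises $Y$ and acts on $U_Y$ by scalars. Let $R_Y$ be the kernel of this action. Let $T_Y$ be the maximal 2-torus of $G_Y$ fixing $0$ and $\infty$. By M4, $T$ centralises $T_Y$. Hence
$$T_Y\le T,\qquad T=T_YR_Y,\qquad T/R_Y\cong\mathbb Z(2^\infty).$$

If $s\in R_Y^\#$, then $v$ stabilises the line $F(s)\supseteq Y$ and fixes infinitely many of its points. By M4, $F(s)=Y$. Thus $R_Y\cap R_{Y'}=1$ for distinct $Y,Y'\in\mathcal L$.

By F4 we have $|\mathcal L|\ge2$. So the infinite group $R_Y$ embeds in $\mathbb Z(2^\infty)$. It follows that $R_Y\cong\mathbb Z(2^\infty)$, that $r=2$, and that $|\mathcal L|\le3$.

Choose $w_Y=\mu_a$ with $a\in U_Y^\#$. It inverts $T_Y$ and centralises $R_Y$, so it normalises $T$ and permutes $\mathcal L$. It cannot stabilise another line $Y'\in\mathcal L$. If it did, it would invert the scalars on $Y'$, among which $R_Y$ acts faithfully.

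Hence $\mathcal L=\{Y_1,Y_2,Y_3\}$, where $Y_k=F(v_k)$ and $v_1,v_2,v_3$ are the involutions of $T$. Write $U_k,R_k,w_k$ for the corresponding objects. Each $w_k$ interchanges the other two lines and their involutions.

The involution of $T_{Y_1}$ commutes with $w_1$, so it is $v_1$ and acts trivially on $Y_1$. Thus $G_{Y_1}\cong\mathrm{SL}_2(K_{Y_1})$, and $w_1$ has order 4. By M2, $U$ is nonabelian. The abelian groups $U_1,U_2,U_3$ generate $U$ by F4, and $w_1w_2\in H$ permutes them cyclically. Therefore **no two of them commute**.

By F6, a definable subgroup of $U_k$ invariant under an infinite group of scalars is $1$ or $U_k$. Note that $R_1$ induces infinite groups of scalars on $U_2$ and $U_3$. We deduce that $(U_1<U)$ is a Frobenius pair, as follows.

- Let $a\in U_1^\#$. The group $C_U(a)$ is normalised by $R_1$, and by $v_2$ and $v_3$, which invert $a$. If it meets $U_2$ nontrivially, it contains $U_2$. Then $C_{U_1}(U_2)$ is nontrivial and $T$-invariant, so $U_1$ and $U_2$ commute, a contradiction. The same holds for $U_3$. By F4, $C_U(a)=U_1$.
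- The group $N_U(U_1)$ is $T$-invariant. If it meets $U_2$ nontrivially, it contains $U_2$. Since $R_1$ centralises $U_1$, so does $[R_1,U_2]=U_2$, a contradiction. The same holds for $U_3$. By F4, $N_U(U_1)=U_1$.

So the $U$-conjugates of $U_1^\#$ cover a generic subset of $U$. By symmetry, so do those of $U_2^\#$. As $U$ is connected, these sets meet. Taking centralisers gives $U_1^u=U_2$ for some $u\in U$.

Now $v_1^u$ centralises $U_2$, while $v_1$ inverts it. So the element $v_1v_1^u\in U$ inverts $U_2$. This is impossible, as $N_U(U_2)=U_2$ is abelian without involutions. Step 1 is proved.

**Step 2. The group $G$ is 3-transitive.**

By Step 1 and F4, any involution of $H$ inverts $U$. So $U$ is abelian, written additively from now on, and $H$ has a unique involution $i$. Thus each pair of points is the fixed set of exactly one involution.

Let $\hat H=C_G(i)$, the stabiliser of $\{0,\infty\}$. Let $J$ be the set of involutions in $\hat H\setminus H$. Taking fixed sets is a bijection from $J$ to the set of pairs $\{a,-a\}$ with $a\in U^\#$.

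Let $S$ be a Sylow 2-subgroup of $\hat H$, with maximal 2-torus $T'\le H$. Since $J\neq\emptyset$, we have $S\not\le H$. By Lemma 3, all elements of $S\setminus H$ are involutions inverting $T'$. So $S\cap H$ centralises $T'$, and equals $T'$ by F3. Hence $S=T'\langle j\rangle$ for any $j\in S\setminus H$, and $S\setminus H$ is a single $T'$-class. By Sylow conjugacy, $H$ is transitive on $J$, and therefore on $U^\#$. Step 2 is proved.

Fix $j\in J$ with fixed points $\pm e$, and put $L=C_H(e)$. Then $L$ has no involutions, and $C_H(j)=L\times\langle i\rangle$. If $L=1$, we are done by F7. **Assume that $L\neq1$.**

**Step 3. If $u\in H^\#$ fixes a third point, then $F(u)$ is a line and no 2-element inverts $u$.**

Suppose that the nontrivial kernel of $\varphi=u-1\in\operatorname{End}(U)$ is finite. Then $\varphi$ is surjective, and by Step 2 the group $U$ has prime exponent $p$. The union $W$ of the finite groups $\ker\varphi^k$ is infinite. The connected group $d(u)^\circ$ centralises each of them, so $u^m$ centralises $W$ for some $m\ge1$.

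Write $z^m-1=(z-1)^kf(z)$ in $\mathbb F_p[z]$, with $f(1)\ne0$. Then $f(u)$ is injective on $W$, so $\varphi^k$ annihilates $W$. This contradicts the finiteness of $\ker\varphi^k$.

So $Y=F(u)$ is a line. Since $G_{(Y)}$ has no involutions, M4 shows that the stabiliser of $Y$ is $G_Y\times G_{(Y)}$, and that its 2-elements lie in $G_Y$. A 2-element inverting $u$ stabilises $Y$, so it centralises $u$. This forces $u^2=1$, contrary to Step 1.

**Step 4. The torus $T$ is central in $H$.**

Let $T'\langle j\rangle$ be a Sylow 2-subgroup of $\hat H$ containing $j$. We show, by induction on its order, that each $t\in T'$ centralises $L$. Suppose that $t^2$ does. Then $L$ centralises $jt^2=j^t$, so $L\le L^t\times\langle i\rangle$. Since $L$ is 2-divisible, $L\le L^t$, and hence $L=L^t$. For $\ell\in L$, the element $\ell^{-1}\ell^t\in L$ is inverted by $t$. By Step 3 it is trivial, as required.

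Two Sylow 2-subgroups of $\hat H$ containing $j$ are conjugate under $C_H(j)$, by their description in Step 2. But $C_H(j)=L\langle i\rangle$ centralises $T'\langle j\rangle$. So each element of $J$ lies in a *unique* Sylow 2-subgroup of $\hat H$.

We now show, by induction on its order, that each 2-element $t\in H$ lies in $T'$. Suppose that $Z=\langle t^2\rangle\le T'$. Both $j$ and $t$ normalise $Z$. By F1, $d(jt)$ contains a 2-element $k\notin H$, and $k\in J$ by Lemma 3. Modulo $Z$, both $j$ and $t$ invert $d(jt)$, so they commute with $k$. Thus $\langle j,k,Z\rangle$ and $\langle t,k,Z\rangle$ are finite 2-groups. Uniqueness gives first $k\in T'\langle j\rangle$, and then $t\in T'$.

So $T=T'$ is normal in the connected group $H$. By F2 it is central.

**Step 5. Contradiction.**

By F6, $U$ is a finite-dimensional vector space over an algebraically closed field $K$, with $H$ acting linearly and $d(T)$ by scalars. Take $u\in L^\#$ and put $Y=F(u)$. Then $U_Y$ is a $K$-subspace. The group $d(T)$ acts on it by scalars of both $K$ and $K_Y$, and generates both fields. So the two fields coincide on $U_Y$, and $U_Y=Ke$.

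The involution $j$ commutes with $u$, so it stabilises $Y$. By M4 it acts there as $\lambda e\mapsto\lambda^{-1}e$. Any $c\in U^\#$ has the form $eh$ with $h\in H$, and then
$$(\lambda c)j=(\lambda e)jh^j=\lambda^{-1}(eh^j)=\lambda^{-1}(cj).$$

Let $\sigma_\lambda$ be multiplication by $\lambda\in K^\times$, extended to fix $\infty$. It commutes with $H$, and we have just shown that $j$ inverts it. So it normalises $U_\infty$ and $U_0=U_\infty^j$, hence $G$. Therefore $\sigma_\lambda^2=jj^{\sigma_\lambda}\in G$. As $K$ is algebraically closed, every $\sigma_\lambda$ lies in $H$.

Let $k\in J$, and let $\lambda$ be an eigenvalue of $jk\in H$. The element $jk\sigma_\lambda^{-1}$ fixes a third point and is inverted by $j$. By Step 3 it is trivial. So $k=j\sigma_\lambda$, and the fixed points of $k$ are $\pm\sqrt\lambda\,e$. Every element of $U^\#$ is fixed by some $k\in J$. Hence $U=Ke$ and $L=1$, a contradiction. ∎

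### 5.2. Nilpotent root groups with involutions

**Proposition 5.** *If $G$ has odd type and $U$ is nilpotent with an involution, then $G$ has a definable regular abelian normal subgroup.*

*Proof.* The connected nilpotent group $U$ has a unique maximal 2-torus $T_0$, which is nontrivial by F3. It is normal in the connected group $G_\infty$, hence central.

Choose $t\in T_0$ of order 4. For $x=\infty g$, put $t_x=t^g$ and $s_x=t_x^2$. These elements do not depend on the choice of $g$, and $s_x$ fixes only $x$. Write $s=s_\infty$.

The set $Y=F(H)$ is infinite, since $T_0\le C_U(H)$. The group $Z=G_Y\cap H$ is central in $G_Y$. The quotient $\bar G=G_Y/Z$ is sharply 2-transitive on $Y$, with point stabiliser isomorphic to $U_Y$.

In a sharply 2-transitive group, all involutions are conjugate and a point stabiliser contains at most one. So the involutions of $\bar G$ are the $\bar s_y$ for $y\in Y$, and $T_0\cong\mathbb Z(2^\infty)$. The group $U_Y$ acts regularly by conjugation on
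$$D=\{\bar s\bar s_y:y\in Y\setminus\{\infty\}\}.$$

We now run the Key Lemma of [ACD] in $\bar G$; for this special case see also [BN, Chapter 11] and [ABW]. An element commuting with both $\bar s$ and $\bar s\bar s_y\in D$ fixes two points, so it is trivial. By F4, $\bar s$ inverts the centraliser of each element of $D$. These centralisers are thus infinite abelian groups without involutions.

Put $A=C_{\bar G}(\bar s\bar s_0)$. Each $a\in A^\#$ lies in $D$, since $\bar sa$ is an involution. Hence $C_{\bar G}(a)=A$. It follows that $M=N_{U_Y}(A)$ is regular on $A^\#$. By F6, $A\rtimes M\cong K_+\rtimes K^\times$, with $\operatorname{char}K\ne2$. In particular $M$ has a nontrivial 2-torus, so $T_0\le M$.

Let $\hat A$ be the preimage of $A$ in $G_Y$. Commutation in $\hat A$ defines a biadditive, $K^\times$-invariant map $\omega:K\times K\to Z$. Put $f(b)=\omega(1,b)$, so that $\omega(a,b)=f(b/a)$ for $a\ne0$. Biadditivity gives
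$$f\!\left(b\left(\frac1a+\frac1{a'}-\frac1{a+a'}\right)\right)=1$$
whenever $a$, $a'$ and $a+a'$ are nonzero. Choosing $a,a'$ so that the inner bracket is nonzero shows that $f$ is trivial. So $\hat A$ is abelian.

The endomorphism $a\mapsto a^{-1}a^s$ of $\hat A$ has kernel $Z$. Its image $A_0$ is $t$-invariant and maps onto $A$. Moreover $A_0\cong K_+$, with $t$ acting as $\sqrt{-1}$.

A square root of $\bar s\bar s_0$ in $A$ conjugates $\bar s$ to $\bar s_0$. So some element of $A_0$ sends $\infty$ to $0$, and $t_0\in A_0t$. For $m\not\equiv0\pmod4$, every element of $A_0t^m$ is $A_0$-conjugate to $t^m$. By 2-transitivity we obtain:

> For all $x,y\in X$, a word in $t_x,t_y$ with exponent sum $m\not\equiv0\pmod 4$ equals $t_z^m$ for some $z\in X$.

Given $x,y,w\in X$, apply this three times:
$$t_xs_xs_y=t_z,\qquad t_zs_w=t_{z'}^3,\qquad s_xs_ys_w=t_x^{-1}t_{z'}^3=s_{z''}.$$
Hence $\{s_xs_y:x,y\in X\}=\{ss_z:z\in X\}$ is a nontrivial definable normal subgroup of $G$. It is inverted by $s$, so it is abelian. Being transitive, it is regular. ∎

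### 5.3. Proof of Theorem B and the Corollary

Apply Lemma 2 to $G$.

In case (a), let $A$ be the regular abelian normal subgroup. Then $AU$ is normal in $G=AG_\infty$, so $G=AU$. Thus the Moufang set is not proper.

In case (b), $G=\mathrm{PGL}_{m+1}(K)$ on $\mathbb P^m(K)$, by F7. The unipotent radical of $G_\infty$ is self-centralising, so the normal subgroup $U$ meets it nontrivially. Thus $U$ contains a transvection. As this element fixes only one point, $m=1$.

In case (c), suppose that $U$ has an involution. Then $U$ contains $\mathbb Z(2^\infty)$ by F3, so it is nilpotent by hypothesis. Proposition 5 puts us in case (a). If $U$ has no involution, Proposition 4 applies. This proves Theorem B.

For the Corollary, the conjugates of the given normal subgroup form a Moufang set. They are connected, as $X$ has degree 1. So the little projective group $G$ is definable, by Zilber's indecomposability theorem.

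By the argument above, either $G=\mathrm{PSL}_2(K)=\mathrm{PGL}_2(K)$, or $G=A\rtimes U$. In the second case $G=\mathrm{AGL}_1(K)$, by F6. The original group normalises $G$, so it acts by semilinear transformations. It induces no nontrivial field automorphism, by F6, and therefore equals $G$. ∎

## 6. Proof of Theorem C

Let $G$ be a Zassenhaus group on an infinite set $X$. Put $n=\operatorname{rk}X$ and $H=G_{x,y}$, and fix $h\in H^\#$.

The normal subgroup $G^\circ$ is transitive, so $X$ has degree 1. The $G^\circ$-orbits on pairs of distinct points are finite in number and all have the same rank. Hence there is only one. Apply Lemma 2 to the 2-transitive group $G^\circ$.

**Case (a).** The regular abelian normal subgroup $A$ is the unique minimal definable normal subgroup of $G^\circ$, so it is normal in $G$. Then $h$ is an automorphism of $A$ with exactly two fixed points. So $A$ contains an involution, and by 2-transitivity it has exponent 2.

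The endomorphism $h-1$ of the connected group $A$ has kernel of order 2, so it is surjective. Thus $h^2-1=(h-1)^2$ has kernel of order 4. So $h^2$ fixes exactly four points, which is impossible.

**Case (b).** By F7 and the triviality of three-point stabilisers, $G^\circ=\mathrm{PGL}_2(K)$ on $\mathbb P^1(K)$. This group is 3-transitive, so $G=G^\circ$.

**Case (c).** Suppose that $H\cap G^\circ=1$, so that $G^\circ$ is sharply 2-transitive. By Lemma 1, the stabiliser of $x$ in $G^\circ$ contains an involution. This involution is unique, so it commutes with $h$ and stabilises $F(h)=\{x,y\}$. It therefore lies in $H\cap G^\circ$, a contradiction.

So $H\cap G^\circ\neq1$. By case 1 of Lemma 1, $H$ contains an involution. Let $I$ be its conjugacy class in $G$. We finish with the rank version of a classical count.

Every pair of points is the fixed set of a member of $I$, so $\operatorname{rk}I\ge2n$. The set
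$$\{(j,z)\in I\times X:zj\ne z\}$$
therefore has rank at least $3n$. The equivariant map $(j,z)\mapsto(z,zj)$ sends it onto the set of pairs of distinct points, so each fibre has rank at least $n$. The fibre over $(x,y)$ embeds in a coset of $H$. Hence $\operatorname{rk}H\ge n$.

The group $H$ acts freely on $X\setminus\{x,y\}$, which has rank $n$ and degree 1. So it acts transitively. Thus $G$ is sharply 3-transitive, and F7 applies. ∎
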